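# On the converse to Veech's dichotomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct quadratic differentials in genus two and three that satisfy the Veech dichotomy and share no branched cover with a lattice surface. In the opposite direction, we prove that the Veech dichotomy characterizes lattice surfaces in $\mathcal H(4)$, in $\mathcal H(6)$, and in $\mathcal H^{hyp}(2g-2)$ for every $g$.

## 1. Introduction

A *flat surface* is a translation surface $(X,\omega)$ or a half-translation surface $(Y,q)$, without marked points. A direction is *periodic* if the surface is a union of cylinders in that direction. It is *uniquely ergodic* if its foliation is minimal and has only one non-atomic transverse invariant measure up to scale. Veech [Ve] proved that lattice surfaces satisfy the **Veech dichotomy**:

* **(I)** every saddle connection direction is periodic;
* **(II)** every other direction is uniquely ergodic.

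### Previous results on the converse

* For translation surfaces of genus two, the dichotomy implies the lattice property (McMullen [M2]; see also Cheung–Masur [CM]). Nipper [Ni] showed that a particular family in genus three fails the dichotomy.
* Smillie and Weiss [SW2], building on Hubert–Schmidt, found non-lattice surfaces of genus five and higher that satisfy the dichotomy. These examples, like those of Cohen–Weiss [CW], are branched covers of lattice surfaces.
* Lanneau and Nguyen [LN] found surfaces that satisfy (I) and are not such covers, including some in $\mathcal Q(8)$ and $\mathcal Q(3,2,-1)$. In the remaining directions their theorem gives minimality only. Property (I) does not imply (II), by Cheung–Hubert–Masur [CHM].
* Gottlieb Fenves [GF], extending Lanneau–Nguyen–Wright [LNW], proved that a surface is a lattice surface if every cylinder direction is periodic *with commensurable moduli*. The dichotomy does not give commensurability.

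To my knowledge, two questions have remained open. Must a flat surface satisfying the dichotomy come from a lattice surface by a covering construction? Does the converse to Veech's theorem hold in any stratum of translation surfaces beyond genus two? We answer both.

### New results

Let $\mathcal Q$ be $\mathcal Q(8)$ (genus three) or $\mathcal Q(3,2,-1)$ (genus two). For $(Y,q)\in\mathcal Q$, let $(X,\omega)$ be the orientation double cover, with involution $\tau$. The anti-invariant cohomology $H^1(X;\mathbb R)^-$ is four-dimensional and contains the plane $S$ spanned by $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$.

Let $K$ be a real quadratic field. Following [M3], call $(Y,q)$ a *$K$-eigenform* if $S$ is defined over $K$ and its Galois conjugate is its symplectic complement $S^\perp$.

**Theorem A.**

1. *On every $K$-eigenform in $\mathcal Q$, each direction parallel to a nonzero absolute period of $\omega$ is periodic. Every other direction is uniquely ergodic on $Y$.*
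2. *For each $K$, there is a dense subset of $\mathcal Q$ consisting of $K$-eigenforms that satisfy the Veech dichotomy and share no branched cover with any lattice surface.*

The periodicity assertion is essentially due to [LN], and we include a proof. The unique ergodicity assertion and part 2 are new.

**Theorem B.** *Let $X$ be a translation surface satisfying the Veech dichotomy. If $X$ has genus at most four, or lies in a hyperelliptic component of any genus, then its orbit closure has rank one.*

*In particular, a surface in $\mathcal H(4)$, $\mathcal H(6)$ or $\mathcal H^{hyp}(2g-2)$ satisfies the Veech dichotomy if and only if it is a lattice surface.*

Theorem A concerns the foliations on $Y$ and makes no claim of unique ergodicity on $X$. Whether a primitive non-lattice *translation* surface can satisfy the dichotomy remains open outside the cases settled by Theorem B.

### Method

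We use two ideas. The first loosely resembles an argument in Aulicino and Nguyen's classification of rank two orbit closures [AN], and the second draws on the cylinder techniques used there.

The first is to degenerate without losing rank, determine the possible limit curves, and discard those that cannot account for the orders of the zeros. We do this inside the Prym variety. A second invariant measure would force the curve to break into at most four elliptic curves, whereas a zero of order four requires five.

The second is to work with equivalence classes of cylinders, slit tori, and the bound that rank imposes on independent twists. Combined with the classification theorems that followed [AN], this gives Theorem B.

## 2. Conventions

A $\mathrm{GL}_2^+(\mathbb R)$-orbit closure $\mathcal M$ is an immersed orbifold, linear in period coordinates [EMM]. We work on its normalization. Write $\Sigma$ for the zeros of $\omega$, $T\subset H^1(X,\Sigma;\mathbb R)$ for the real tangent space, and $p$ for the projection to absolute cohomology.

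The space $p(T)$ is symplectic [AEM], and the *rank* is $\frac12\dim p(T)$. We call $\mathcal M$ *arithmetic* if $T$ is defined over $\mathbb Q$. If the rank is one and $p|_T$ is injective, then $\mathcal M$ is a closed orbit. By Smillie's theorem it then consists of lattice surfaces.

**Lemma 2.1** (cf. [M3]). *Let $\mathcal M$ be arithmetic of rank two, and let $X\in\mathcal M$. Suppose the plane $S\subset p(T)$ spanned by $\operatorname{Re}\omega,\operatorname{Im}\omega$ is defined over a real quadratic field $\mathbb Q(\sqrt d)$ and has conjugate $S^\perp$. Then the orbit closure of $X$ has rank one.*

*Proof.* The operator equal to $\sqrt d$ on $S$ and $-\sqrt d$ on $S^\perp$ is rational. After multiplying $d$ by a square, it is integral. The same formula defines a continuous field of operators on $\mathcal M$, integral along the orbit of $X$. This field is therefore locally constant on the orbit closure, and so is its eigenspace $S$. ∎

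## 3. Degenerating the curve inside its Prym variety

Fix a $K$-eigenform, scaled so that $X$ has area one. Then $X\in\mathcal H(4,4)$ or $X\in\mathcal H(4,1,1)$. In both cases **$\omega$ has a zero of order four**.

Let $\Lambda=H_1(X;\mathbb Z)^-$. Since $X\to Y$ has zero or two branch points, $\Lambda$ has a basis $a_j-\tau a_j,\ b_j-\tau b_j$ for $j=1,2$. In particular all intersection numbers in $\Lambda$ are even.

Write $\Lambda\otimes\mathbb R=V_1\oplus V_2$, where $V_1$ annihilates $S^\perp$ and $V_2$ annihilates $S$. These planes are Galois conjugate. For a suitable nonsquare integer $d>0$, the operator $J$ equal to $\sqrt d$ on $V_1$ and $-\sqrt d$ on $V_2$ preserves $\Lambda$. Neither plane contains a nonzero element of $\Lambda$.

Put $(X_t,\omega_t)=\operatorname{diag}(e^t,e^{-t})(X,\omega)$. Let $\eta_t$ be an anti-invariant holomorphic form of area one orthogonal to $\omega_t$, and put $\eta=\eta_0$. The real and imaginary parts of $\eta_t$ span $S^\perp$. Riemann's bilinear relations give
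$$\gamma\cdot\gamma'=\operatorname{Im}\Big(\overline{\omega_t(\gamma)}\,\omega_t(\gamma')+\overline{\eta_t(\gamma)}\,\eta_t(\gamma')\Big)\qquad(\gamma,\gamma'\in\Lambda\otimes\mathbb R).\tag{1}$$
For $\gamma\notin V_1$, Forni's variational formula for the Hodge norm [Fo, §2] gives
$$\Big|\frac{d}{dt}\log|\eta_t(\gamma)|\Big|\le B(t):=\Big|\int_{X_t}(\eta_t/\omega_t)^2\,dA\Big|\le1,\tag{2}$$
where $dA$ is flat area.

The lattice $L_t=(\omega_t,\eta_t)(\Lambda)\subset\mathbb C^2$ has constant covolume. Let $\operatorname{sys}(t)$ be the length of its shortest nonzero vector. Define
$$f_t:X_t\to\mathbb C^2/L_t,\qquad f_t(z)=2\int_{z_0}^z(\omega_t,\eta_t).$$
This is well defined, because twice the period over a loop $c$ is the period over $c-\tau c$. Put $\Theta=\frac i4(dz_1\wedge d\bar z_1+dz_2\wedge d\bar z_2)$. By (1), evenness, and the normalization of the forms,
$$\Theta(L_t,L_t)\subset\mathbb Z,\qquad\int_{X_t}f_t^*\Theta=4.\tag{3}$$

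**Lemma 3.1.** *Let $t_n$ be a sequence with $\inf_n\operatorname{sys}(t_n)>0$.*

* *(a) There is $C$ such that $|\int_c\eta_{t_n}|\le1+C\operatorname{length}(c)$ for all $n$ and all paths $c$ on $X_{t_n}$.*
* *(b) $\limsup B(t_n)<1$.*

*Proof.* We prove each assertion by contradiction, so we may pass to subsequences. Write $n$ for $t_n$. Choose the phase of $\eta_n$ so that the integral in (2) is nonnegative.

*The limit curve.* By Mahler's criterion, we may assume $L_n$ converges to a lattice $L$. The form $\Theta$ is integral on $L$. Also $L$ is preserved by $\operatorname{diag}(\sqrt d,-\sqrt d)$, so by discreteness it has no nonzero vector on a coordinate axis.

Let $D_n\subset\mathbb C^2$ be the periodic divisor lifting $(f_n)_*[X_n]$. By (3), these divisors have locally uniformly bounded area. Bishop's compactness theorem [Ch, §§15–16] gives a subsequence converging to an effective $L$-periodic divisor $D$. The convergence holds as currents, and the supports converge locally in the Hausdorff sense. Write $D/L=\sum m_jC_j$ with $C_j$ irreducible. Then
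$$\sum_jm_j\int_{C_j}\Theta=4.\tag{4}$$

The form $dz_1$ does not vanish identically on any $C_j$. Otherwise $C_j$ would be an elliptic curve with periods on the $z_2$-axis. Thus $D$ meets every line $\{z_1=\text{const}\}$ in a discrete set.

It follows that each point of $D$ is the centre of arbitrarily small bidiscs $U\times U'$ with $D\cap(\overline U\times\partial U')=\emptyset$. For such a bidisc and large $n$:

$(*)$ The projections $z_1:D_n\cap(U\times U')\to U$ and $z_1:D\cap(U\times U')\to U$ are proper and have the same degree, counted with multiplicity.

Properness follows from convergence of supports. Equality of the degrees follows by integrating the pullback of a compactly supported area form on $U$.

*(a)* It suffices to find $\delta>0$ such that paths of length at most $\delta$ satisfy $|\int\eta_n|\le1$. If there is none, take paths $c_n$ with lengths tending to zero and $|\int_{c_n}\eta_n|>1$.

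Lift $f_n\circ c_n$ to $\mathbb C^2$, starting in a fixed compact set. Stop each lift when it first reaches distance one from its starting point. A Hausdorff limit of these arcs is a connected subset of $D$, with more than one point, on which $z_1$ is constant. This contradicts discreteness.

*(b)* Suppose $B(t_n)\to1$, and put $\psi_n=\eta_n/\omega_n$. Then
$$2\int(\operatorname{Im}\psi_n)^2\,dA=\int\big(|\psi_n|^2-\operatorname{Re}\psi_n^2\big)\,dA=1-B(t_n)\longrightarrow0.\tag{5}$$

Near a general point, $D$ is $m$ times a graph $z_2=\varphi(z_1)$. Take a bidisc as in $(*)$, small enough to embed in every $\mathbb C^2/L_n$. Let $\varphi_n(z_1)$ be the mean of $z_2$ over the $m$ points of $D_n$ in the bidisc above $z_1$. The functions $\varphi_n$ are holomorphic and converge locally uniformly to $\varphi$.

Away from branch values, $\varphi_n'$ is the mean of $\psi_n$ over the same points. By (5), $\operatorname{Im}\varphi_n'\to0$ in $L^2(U)$. Hence $\varphi'$ is real, and therefore constant.

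So $D$ is a locally finite sum of affine lines, and every $C_j$ is an elliptic curve. Each $\int_{C_j}\Theta$ is a positive integer, so (4) gives $\sum m_j\le4$. Thus at most four lines of $D$, counted with multiplicity, pass through any point. Each is a graph over $z_1$. Consequently the degree in $(*)$ is at most four for a sufficiently small bidisc about any point of $D$.

Now lift the image of a zero of order four to a point $w_n\in D_n$ in a fixed compact set. We may assume $w_n\to w\in D$. Since $f_n^*dz_1=2\omega_n$, the map $z_1\circ f_n$ has local degree five at that zero. This contradicts $(*)$ at $w$. ∎

## 4. Proof of Theorem A

Rotate so that the direction under consideration is vertical.

An invariant probability measure $\mu$ for the unit-speed vertical flow on $X$ has an asymptotic cycle $\rho(\mu)\in H_1(X;\mathbb R)$. It is Poincaré dual to the associated transverse measure, depends linearly on $\mu$, and satisfies $\omega(\rho(\mu))=i$. If $\mu$ is ergodic, then $\rho(\mu)=\lim[c_\ell]/\ell$, where $c_\ell$ is a typical orbit segment of length $\ell$ closed by a bounded path. A minimal component carries only finitely many ergodic measures [Ka].

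Call the ray *recurrent* if $\limsup_{t\to\infty}\operatorname{sys}(t)>0$. The use of (2) to control invariant measures goes back to Forni [Fo] and McMullen [M4].

**Lemma 4.1.** *If the ray is recurrent, then $\eta(\rho(\mu))=0$ for every $\mu$.*

*Proof.* We may assume $\mu$ is ergodic. Choose $t_n\to\infty$ with $\operatorname{sys}(t_n)$ bounded below. On $X_{t_n}$ the loop $c_\ell$ has length $e^{-t_n}\ell+O_n(1)$. Applying Lemma 3.1(a) and letting $\ell\to\infty$ gives
$$|\eta_{t_n}(\rho(\mu))|\le Ce^{-t_n}.$$

Suppose $\eta(\rho(\mu))\ne0$. Integrating (2) for the anti-invariant part of $\rho(\mu)$ then gives $\int_0^\infty(1-B(t))\,dt<\infty$. So there are $s_n\in[t_n,t_n+1]$ with $B(s_n)\to1$. Since $\operatorname{sys}(s_n)\ge e^{-1}\operatorname{sys}(t_n)$, this contradicts Lemma 3.1(b). ∎

**Lemma 4.2.** *If the ray is not recurrent, there is $0\neq\gamma\in\Lambda$ with $\operatorname{Re}\omega(\gamma)=0$ and $|\eta_t(\gamma)|=o(e^t)$.*

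*Proof.* Use $J$ to regard $\Lambda\otimes\mathbb Q$ as a plane over $K$. Suppose $\gamma,\gamma'\in\Lambda$ are independent over $K$ and both have length below $\varepsilon$ in $L_t$. Then $\gamma,J\gamma,\gamma',J\gamma'$ span a sublattice of covolume at most $d\varepsilon^4$. For small $\varepsilon$ this is impossible. By continuity in $t$, the shortest vectors therefore lie in one fixed line $K\gamma$, with $\gamma\in\Lambda$, for all large $t$.

Put $N_t(\gamma)=|\omega_t(\gamma)\eta_t(\gamma)|$. If $\gamma'=(a+bJ)\gamma$ is a nonzero element of $\Lambda$, then
$$N_t(\gamma')=|a^2-db^2|\,N_t(\gamma).$$
The rationals $a,b$ have bounded denominators, so the factor $|a^2-db^2|$ is bounded below. Hence $N_t(\gamma)=O(\operatorname{sys}(t)^2)\to0$.

By (2), $N_t(\gamma)\ge|\operatorname{Re}\omega(\gamma)|\,|\eta(\gamma)|$, and $\eta(\gamma)\neq0$. So $\operatorname{Re}\omega(\gamma)=0$. Then $|\omega_t(\gamma)|=e^{-t}|\omega(\gamma)|\ne0$, and the second assertion follows. ∎

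### Directions not parallel to a period

By Lemma 4.2 the ray is recurrent. There are no vertical cylinders, so $X$ is a union of minimal components.

A non-atomic transverse measure on $Y$ gives, after scaling, a flow-invariant and $\tau$-invariant probability measure $\nu$ on $X$. Since $\tau$ reverses the flow, $\rho(\nu)$ is anti-invariant. It is therefore determined by the equations $\omega(\rho(\nu))=i$ and $\eta(\rho(\nu))=0$. Hence $\rho(\nu)=\rho(dA)$.

The difference of these two transverse measures has zero periods and no atoms. Integrating it gives a continuous function on $X$ that is constant along leaves. This function is constant on each minimal component, so the difference vanishes.

Thus $Y$ has only one non-atomic transverse measure up to scale. In particular it has only one minimal component, and the direction is uniquely ergodic.

### Directions parallel to a period

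This is a version of McMullen's flux argument [M1]. Suppose there is a minimal component. It contains an invariant set $E$ of positive area on which normalized area $\mu$ is ergodic. Write $\rho=\rho(\mu)$.

We claim there is a nonzero $\gamma=\gamma_1+\gamma_2\in\Lambda$, with $\gamma_j\in V_j$, such that
$$\operatorname{Re}\omega(\gamma)=0,\qquad\gamma_2\cdot\rho=0.$$
If the ray is recurrent, Lemma 4.1 shows that any nonzero $\gamma$ with vertical period will do. Otherwise take $\gamma$ from Lemma 4.2. The ergodic theorem and Cauchy–Schwarz give
$$|\eta_t(\rho)|\le e^{-t}\int|\eta_t/\omega_t|\,d\mu\le e^{-t}\operatorname{area}(E)^{-1/2}.$$
By (1), $|\gamma_2\cdot\rho|\le|\eta_t(\gamma)|\,|\eta_t(\rho)|\to0$. This proves the claim.

For $c\in H_1(X;\mathbb Z)$, the numbers $\gamma_1\cdot c$ and $\gamma_2\cdot c$ are conjugate elements of $K$ with bounded denominators. By (1), $\gamma_1\cdot c$ is a fixed nonzero multiple of $\operatorname{Re}\omega(c)$.

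Take a horizontal interval $I$ in the minimal component. Let $c_n$ be the loop formed by following a $\mu$-typical orbit from $I$ to its $n$-th return and closing it along $I$. Then $\gamma_1\cdot c_n$ is bounded.

The numbers $\gamma_2\cdot c_n$ are Birkhoff sums of a bounded function of mean zero over an ergodic map. By Atkinson's theorem [At], such sums tend to zero along a subsequence. Along that subsequence, the rational numbers $(\gamma_1\cdot c_n)(\gamma_2\cdot c_n)$ have bounded denominators and tend to zero. Some of them therefore vanish, so $\operatorname{Re}\omega(c_n)=0$ for some $n\ge1$. The orbit is then closed, a contradiction. This proves part 1.

### The examples

Call a $K$-eigenform *rational* if all relative periods of $\omega$ lie in $K+iK$. We no longer normalize the area.

*Rational eigenforms satisfy the dichotomy.* The absolute periods have rank four, so they span $K+iK$ over $\mathbb Q$. Every saddle connection is therefore parallel to an absolute period, and part 1 applies.

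*They are dense in $\mathcal Q$.* As a rational symplectic space, $H^1(X;\mathbb Q)^-$ is isomorphic to $K^2$ with the form $\operatorname{tr}_{K/\mathbb Q}\det$. So there is a symplectic plane $S$ defined over $K$ with conjugate $S^\perp$. Its $\mathrm{Sp}_4(\mathbb Q)$-orbit is dense among real symplectic planes. For each plane in this orbit, the $K$-points are dense in its preimage in $H^1(X,\Sigma;\mathbb R)^-$. Density follows in period coordinates.

*Those with $X$ non-lattice are dense.* Let $r$ span the one-dimensional kernel of $p$ on $H^1(X,\Sigma;\mathbb Q)^-$. Deform the periods of a rational eigenform to $[\omega]+i\varepsilon r$, for small real $\varepsilon$. All these surfaces are horizontally periodic by part 1.

For $\varepsilon_0\notin K$, the class $r$ vanishes on every horizontal saddle connection. So for $\varepsilon$ near $\varepsilon_0$ the cylinder decomposition persists. Its circumferences are constants $c_j\in K$, and its heights have the form $h_j+\varepsilon\delta_j$ with $h_j\in K$ and $\delta_j\in\mathbb Q$.

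The $\delta_j$ are not all zero, since $r\neq0$. The area is constant, so $\sum c_j\delta_j=0$, and two of the $\delta_j$ have opposite signs. The ratio of the corresponding moduli is a nonconstant Möbius function of $\varepsilon$ with coefficients in $K$. It takes values in $K\setminus\mathbb Q$ at a dense set of parameters $\varepsilon\in K$. At those parameters $X$ is not a lattice surface, since parallel cylinders on a lattice surface have commensurable moduli [Ve].

*Such an $X$ is primitive.* Suppose $X\to X_0$ is a translation cover of degree $e\ge2$. The absolute periods have rank four, so $X_0$ has genus at least two. Since $X$ has genus at most five, Riemann–Hurwitz gives $e\le4$.

A zero of order four maps, with local degree $e'\le4$, to a point of order $k$ satisfying $e'(k+1)=5$. Hence $k=4$. Riemann–Hurwitz now forces an unramified double cover of a surface in $\mathcal H(4)$. On the locus of such covers, $p|_T$ is injective. By Lemma 2.1, $X$ would then be a lattice surface, a contradiction.

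Finally, a translation surface that does not cover a torus has a unique primitive quotient, and the Veech group of that quotient contains its own [Mö, Theorem 2.6]. If $Y$ shared a branched cover with a lattice surface, then the orientation cover of that lattice surface would have primitive quotient $X$. This would make $X$ a lattice surface. Theorem A is proved. ∎

## 5. Arithmetic orbit closures

In this section $X$ satisfies (I), and its orbit closure $\mathcal M$ is arithmetic.

Triangulate $X$ by saddle connections. Normalize so that one triangle has edge vectors $(1,0),(0,1),(1,1)$ up to sign. Let $F\subset\mathbb R$ be the field generated by the finite slopes of saddle connections. Passing from triangle to triangle shows that $x=\operatorname{Re}\omega$ and $y=\operatorname{Im}\omega$ lie in $H^1(X,\Sigma;F)$. If $F=\mathbb Q$, then $X$ is square-tiled and $\mathcal M$ has rank one.

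For $\sigma\in\operatorname{Aut}(\mathbb C)$, the classes $x^\sigma,y^\sigma$ lie in $T\otimes\mathbb C$. Their projections span a symplectic plane $S^\sigma$.

**Lemma 5.1** (cf. Calta–Smillie [CS]). *If $\sigma|_F\ne\mathrm{id}$, then $S^\sigma\perp S$. Consequently $[F:\mathbb Q]\le\operatorname{rank}\mathcal M$.*

*Proof.* For a periodic slope $s$, the class $y-sx$ is a linear combination of the duals of disjoint core curves. Its conjugate is a combination of the same duals, so
$$\langle y-sx,\ y^\sigma-s^\sigma x^\sigma\rangle=0.$$
The slopes $0,\infty,1$ give $\langle y,y^\sigma\rangle=\langle x,x^\sigma\rangle=0$ and $\langle y,x^\sigma\rangle=-\langle x,y^\sigma\rangle$. The equation becomes $(s^\sigma-s)\langle x,y^\sigma\rangle=0$. Some slope is moved by $\sigma$, so all four pairings vanish.

Automorphisms with distinct restrictions to $F$ thus give pairwise orthogonal symplectic planes in $p(T)\otimes\mathbb C$. This bounds the degree. ∎

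**Proposition 5.2.** *$\mathcal M$ does not have rank two.*

*Proof.* Otherwise $F$ is real quadratic and $S^\sigma=S^\perp$. Lemma 2.1 then says that $\mathcal M$ has rank one. ∎

A *slit torus* in a translation surface is an open subset isomorphic to a flat torus with a segment removed, such that the two sides of the segment are saddle connections. These sides have the same relative homology class $v$, so a slit torus persists under small deformations. Let $a,b$ be a basis of its first homology.

**Proposition 5.3.** *If $\operatorname{rank}\mathcal M\ge3$, no surface in $\mathcal M$ contains a slit torus for which $a,b,v$ are linearly independent functionals on $T$.*

*Proof.* Suppose one does. On any $Z\in\mathcal M$, put $\beta(c,c')=x(c)y(c')-y(c)x(c')$. To each slit torus on $Z$ associate the nonzero class
$$u=\beta(v,b)\,a-\beta(v,a)\,b.$$
Let $\Phi_Z\subset\wedge^2T^*$ be the span of the elements $v\wedge u$ over all slit tori on $Z$.

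*Invariance.* The family $\Phi$ is $\mathrm{GL}_2^+(\mathbb R)$-equivariant. Because slit tori persist, its dimension is lower semicontinuous. So $\Phi$ is a continuous subbundle over the open invariant set where its dimension is maximal. This set has full measure and contains the orbit of $X$.

Let $G_Z$ be the group of automorphisms of $T$ that preserve $\operatorname{span}(x,y)$ and the intersection form, and are the identity on $R=T\cap\ker p$. By Eskin–Filip–Wright [EFW, Theorem 1.2], $G_Z$ is the algebraic hull of the cocycle on $T$. It therefore preserves $\Phi_Z$ almost everywhere. By continuity it does so along the orbit of $X$.

*A generic position.* Put $W=p^{-1}(S^\perp)\cap T$ and $N=(W/R)^*$. Then $N$ is symplectic of dimension at least four. In a space of dimension at least six, a generic plane meets a fixed subspace of dimension at most three trivially. Apply this to $S$ and the symplectic duals of $a$ and $b$, including also the dual of $v$ if $v|_R=0$.

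After replacing $X$ by another point of its dense orbit, it follows that $X$ has a slit torus for which $a,b,v$ are independent on $W$. This property is invariant under $\mathrm{GL}_2^+(\mathbb R)$, so we may keep our normalization of $X$.

Let $\Phi'\subset\wedge^2W^*$ be the restriction of $\Phi_X$. We claim that $\Phi'\cap\wedge^2N$ contains a nonzero decomposable vector. If $v|_R=0$, take $v\wedge u$. Otherwise choose $e\in R$ with $v(e)=1$. For $\lambda\in N$, the automorphism $w\mapsto w+\lambda(w)e$ of $W$ extends to an element of $G_X$. It takes $v\wedge u$ to $(v+\lambda)\wedge u$. Hence $\lambda\wedge u\in\Phi'$ for all $\lambda\in N$, which proves the claim.

The space $\Phi'\cap\wedge^2N$ is $\mathrm{Sp}(N)$-invariant. Now $\wedge^2N$ is the sum of an invariant line and a nontrivial irreducible representation $\wedge_0^2N$. The invariant line contains no nonzero decomposable vector, as $\dim N\ge4$. Hence
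$$\wedge^2_0N\subset\Phi'.\tag{6}$$

*The contradiction.* Choose $\sigma$ nontrivial on $F$. By Lemma 5.1, $\xi=x^\sigma\wedge y^\sigma$ lies in $\wedge^2W\otimes\mathbb C$.

By (I), every slit torus on $X$ contains a closed leaf $c$ parallel to its slit. The class $c$ is integral and is a nonzero real multiple of $u$. Since $\xi(v,c)=\sigma(\beta(v,c))=0$, the bivector $\xi$ annihilates $\Phi_X$.

By (6), $p(x^\sigma)\wedge p(y^\sigma)$ is a multiple of the invariant bivector of $S^\perp$. This is impossible, because it is nonzero and decomposable. ∎

**Lemma 5.4.** *Slit tori with $a,b,v$ independent exist in:*

* *(a) every component of a stratum of abelian differentials of genus at least three;*
* *(b) every locus of rank at least three consisting of the orientation covers of a stratum of quadratic differentials of genus zero or one.*

*Proof.* In each construction the torus can be varied freely with the slit held fixed. This gives independence.

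*(a)* Every component corresponds to a Rauzy class without removable singularities. By Fickenscher [Fi], that class contains a piecewise order reversing permutation
$$\begin{pmatrix}A&w_1&\cdots&w_k&Z\\Z&\bar w_1&\cdots&\bar w_k&A\end{pmatrix},$$
where $\bar w_j$ is the word $w_j$ reversed. Since the genus exceeds one, some word has two consecutive letters $P,Q$.

Suspend the permutation with edge vectors $1+i$ for $A$, $1-i$ for $Z$, and $1$ for every other letter. The resulting polygon is convex. The parallelogram with top $PQ$ and bottom $QP$ glues up to a slit torus.

*(b)* These strata are connected [La], so one example in each suffices. We use the fact that in genus zero, any two prescribed singularities or marked points are joined by a saddle connection when they are sufficiently close on the sphere. Indeed, the rescaled limit $z^k(z-1)^l\,dz^2$, with $k,l\ge-1$, is a complete flat plane. Its shortest path from $0$ to $1$ is a saddle connection, which persists.

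In genus zero, choose a zero of order $k\ge1$. Start with the stratum obtained by replacing $k$ by $k-2$ and deleting two poles. Cut along a saddle connection from the point of order $k-2$ to another pole. Glue in a large pillowcase, cut along an equal segment issuing from one corner. The result lies in the required stratum. The pillowcase is bounded by a closed saddle connection at the zero, and it lifts to a slit torus.

In genus one, suppose first that there are two zeros, of orders $k_1,k_2$. Start with the genus zero stratum in which these orders are $k_1-2,k_2-2$. Insert a slit torus along a saddle connection joining the two points.

If there is only one zero, the stratum is $\mathcal Q(k,-1^k)$, and $k\ge5$ by the rank assumption. The genus zero construction gives a surface in $\mathcal Q(k-4,-1^k)$ with a closed saddle connection at its zero. Insert a slit torus along it. ∎

## 6. Four-dimensional orbit closures of rank two

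Section 5 does not apply to non-arithmetic orbit closures, such as the Eskin–McMullen–Mukamel–Wright locus in $\mathcal H(6)$. The next result holds for any field of definition and in any genus.

**Proposition 6.1.** *Suppose $X$ satisfies (I) and its orbit closure $\mathcal M$ has rank two and dimension four. Then $X$ has a direction without saddle connections in which area is not ergodic.*

Call a periodic direction *parabolic* if its moduli are commensurable. The next lemma uses the positivity of conjugate cylinder areas, as in [GF].

**Lemma 6.2.** *On any fixed translation surface, the ratios of moduli in parabolic directions are uniformly bounded.*

*Proof.* We may assume there are two parabolic directions. The trace field $k$ is then totally real [HL, Theorem 1.1]. After a linear change of coordinates, all relative periods lie in $k^2$ [M1, §9]. Cross products of periods lie in a finitely generated subgroup of $k$. So the absolute values of their nonzero field norms are at least some $\kappa>0$.

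In a parabolic direction, write $c_j,h_j,m_j,A_j$ for the circumferences, heights, moduli and areas. The ratios $A_i/A_j=(m_i/m_j)(c_i/c_j)^2$ are totally positive. If $A$ is the total area, every conjugate of $A_j/A$ therefore lies in $(0,1]$.

The number $c_jh_i$ is a nonzero cross product of periods, and $(c_jh_i)^2=(m_i/m_j)A_iA_j$. Taking field norms gives
$$\kappa^2\le(m_i/m_j)^{[k:\mathbb Q]}\,N_{k/\mathbb Q}(A)^2.$$
This holds for all $i,j$, which proves the lemma. ∎

### Cylinder classes

Work with surfaces of area one. Two cylinders are *equivalent* if their core curves define proportional functionals on $T$. A *class* is an equivalence class of cylinders. For a class $\mathcal C$ with coherently oriented cores $\gamma_j$ and heights $h_j$, put $\operatorname{tw}(\mathcal C)=\sum h_j\gamma_j^*$. Here $\gamma_j^*\in H^1(X,\Sigma;\mathbb Z)$ is intersection with $\gamma_j$.

We use three known results.

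* **(C1)** Shearing a class keeps the surface in $\mathcal M$. In particular $\operatorname{tw}(\mathcal C)\in T$ [W1].
* **(C2)** Equivalent cylinders have the same proportion of their area in any given class [NW].
* **(C3)** The closure of every orbit of the horocycle flow $u_t$ contains a horizontally periodic surface. For a horizontally periodic surface, this closure is a minimal torus of cylinder twists. Its dimension is that of the rational span of the moduli [SW1].

Since $T$ is four-dimensional and symplectic, there are three further consequences.

**(C4) There are no three pairwise disjoint classes.** Their twist vectors would be independent and would span an isotropic subspace.

**(C5) A class remains a full class as long as its cylinders persist.** The functional $\langle\operatorname{tw}(\mathcal C),\cdot\rangle$ on $T$ is a nonzero multiple of evaluation on $\gamma_1$. So $\gamma_1$ determines the twist vector up to scale. An enlarged class would have a non-proportional twist vector, as one sees by evaluating on a saddle connection crossing a new cylinder.

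**(C6) If the horizontal direction is periodic and not parabolic, every shear of a horizontal class is a limit of surfaces $u_{t_k}X$ with $t_k\to\infty$.** The horizontal twists in $T$ form an isotropic subspace, of dimension at most two. The torus in (C3) has dimension at least two. It therefore contains all these twists.

Call a class *isolated* if its area is less than one and no other cylinder is parallel to it. Call a class $\mathcal C$ on $X$ *$\delta$-good* if:

* its direction is not parabolic; and
* there is a class $\mathcal E$, disjoint from $\mathcal C$ and not parallel to it, with $\operatorname{area}\mathcal C+\operatorname{area}\mathcal E>1-\delta$.

**Lemma 6.3.** *Suppose $g_kX\to Z$ with $g_k\in\mathrm{SL}_2(\mathbb R)$, and let $\mathcal C$ be an isolated class on $Z$. For each $\delta>0$ and all large $k$, the corresponding class $\mathcal C_k$ on $X$ is $\delta$-good.*

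*Proof.* Make $\mathcal C$ horizontal. By (C3), some sequence $u_{t_j}Z$ converges to a horizontally periodic surface. The class $\mathcal C$ survives there with the same area. By (C4) and (C5), the remaining cylinders form a single class.

For large $j$ this second class persists on $u_{t_j}Z$, disjoint from $\mathcal C$ and with almost the same area. Pulling back gives a class $\mathcal E$ on $Z$ with $\operatorname{area}\mathcal C+\operatorname{area}\mathcal E>1-\delta$. It is not horizontal, because $\mathcal C$ is isolated. This configuration persists on $g_kX$ for large $k$.

By (I), the direction of $\mathcal C_k$ is periodic, so it contains further cylinders. Their moduli tend to zero as $k\to\infty$. Otherwise, along a subsequence, some of them would have bounded circumference and height bounded below on $g_kX$. They would converge to a further cylinder parallel to $\mathcal C$.

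The moduli in $\mathcal C_k$ stay bounded below. By Lemma 6.2, its direction is eventually not parabolic. ∎

**Lemma 6.4.** *Let $\mathcal C$ be $\delta$-good and let $\delta'>0$. There are $\delta'$-good classes $\mathcal C'$ disjoint from $\mathcal C$ with*
$$\operatorname{area}\mathcal C+\operatorname{area}\mathcal C'>1-\delta.$$
*Their directions can be chosen different from, and arbitrarily close to, the direction of $\mathcal C$.*

*Proof.* Make $\mathcal C$ horizontal and take $\mathcal E$ as in the definition. Let $Z_s$ be obtained from $X$ by shearing $\mathcal C$ by $s$. This leaves $\mathcal E$ unchanged.

By (C2) and (C4), any further cylinder on $Z_s$ parallel to $\mathcal E$ must cross $\mathcal C$. The period of its core has constant imaginary part, while its real part is a nonconstant affine function of $s$. So each such homology class is parallel to $\mathcal E$ for at most one $s$. Outside a countable set of $s$, the class $\mathcal E$ is therefore isolated on $Z_s$.

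Fix such an $s$. By (C6), $u_{t_k}X\to Z_s$ for some $t_k\to\infty$. By Lemma 6.3, the classes on $X$ corresponding to $\mathcal E$ are eventually $\delta'$-good. They are disjoint from $\mathcal C$, and their areas tend to $\operatorname{area}\mathcal E$. Their directions are the images under $u_{-t_k}$ of directions bounded away from the horizontal. So they are non-horizontal and tend to the horizontal. ∎

### Proof of Proposition 6.1

Since $\mathcal M$ has rank two, some surface in it has two disjoint classes [W1, Theorem 1.10]. After a generic perturbation, inequivalent cylinders are never parallel. So some surface in $\mathcal M$ has an isolated class, of area $a\in(0,1)$.

Choose $\delta_n>0$ with $2\sum_{n\ge0}\delta_n<\min(a,1-a)$. By density of the orbit and Lemma 6.3, $X$ has a $\delta_0$-good class $\mathcal C_0$ with area within $\delta_0$ of $a$. Lemma 6.4 inductively gives $\delta_n$-good classes $\mathcal C_n$ with
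$$\mathcal C_n\cap\mathcal C_{n+1}=\emptyset,\qquad\operatorname{area}\mathcal C_n+\operatorname{area}\mathcal C_{n+1}>1-\delta_n.$$

Let $\theta_n$ be the direction of $\mathcal C_n$, and let $P_n$ be its total boundary length. Enumerate the saddle connection directions of $X$. At each step there are infinitely many choices of direction, accumulating at the previous one. We can therefore also choose nested closed intervals $I_n$, for $n\ge1$, such that:

* $\theta_n$ is interior to $I_n$;
* $|I_n|P_n<1/n$;
* $I_n$ misses the $n$-th saddle connection direction.

Their intersection is a direction $\theta$ without saddle connections.

We finish as in Masur–Smillie [MS]. Both $\mathcal C_n$ and $\mathcal C_{n+2}$ nearly fill the complement of $\mathcal C_{n+1}$, so
$$\operatorname{area}(\mathcal C_n\triangle\mathcal C_{n+2})\le\delta_n+\delta_{n+1}.$$
Hence the sets $\mathcal C_{2n}$ converge in measure to a set $E$ with $0<\operatorname{area}E<1$.

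Let $\phi_t$ be the flow in direction $\theta$. The area crossing $\partial\mathcal C_n$ per unit time is at most $|\theta-\theta_n|P_n$. Thus
$$\operatorname{area}(\phi_t\mathcal C_n\triangle\mathcal C_n)\le2|t|/n.$$
So $E$ is invariant, and area is not ergodic. ∎

## 7. Proof of Theorem B

Let $X$ satisfy the dichotomy, and suppose its orbit closure $\mathcal M$ has rank $r\ge2$.

**Genus $g\le4$ and $r\ge3$.** Apisa and Wright [AW] proved that an orbit closure of rank at least $g/2+1$ is either a component of a stratum or the locus of orientation covers of a stratum of quadratic differentials. In the second case, those quadratic differentials have genus $g-r\le1$. Both kinds of locus are arithmetic, so Lemma 5.4 contradicts Proposition 5.3.

**Genus $g\le4$ and $r=2$.** If $X$ has one zero, then $\dim\mathcal M=4$, and Proposition 6.1 contradicts (II).

In general, $\mathcal M$ is non-arithmetic by Proposition 5.2. The rank times the degree of the field of definition is at most $g$ [W2, Theorem 1.5]. So $g=4$ and the field is quadratic. Apisa and Aulicino [AA] proved that the only orbit closure with these invariants is the Eskin–McMullen–Mukamel–Wright locus in $\mathcal H(6)$. Its surfaces have one zero, so it has just been excluded.

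**Hyperelliptic components.** By Apisa [Ap, Main Theorem 2], $\mathcal M$ is a locus of covers of $\mathcal H^{hyp}(2r-2)$ or $\mathcal H^{hyp}(r-1,r-1)$. It has the same dimension as the base component, and the covers are branched only over zeros.

Thus $X$ covers a surface $X_0$ whose orbit is dense in one of these components. Saddle connections of $X_0$ lift to saddle connections of $X$, so $X_0$ satisfies (I). This contradicts Proposition 5.2 if $r=2$. It contradicts Proposition 5.3 and Lemma 5.4(a) if $r\ge3$.

Hence $\mathcal M$ has rank one. If $X$ has a single zero, then $p$ is injective, so $X$ is a lattice surface. The reverse implication is Veech's theorem. ∎
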